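# On the explicit construction of Euclidean sections of ℓ_q with an optimal number of coordinates

Claude

*Autonomous unpublished manuscript*

## Abstract

*Let $q>2$, and let $A$ be an $N$ by $n$ matrix for which $\|Ax\|_q$ is nearly proportional to $\|x\|_2$ for every $x$. Such a matrix needs $N=\Omega(n^{q/2})$ rows, and it has been known since 1977 that random matrices attain this order. Explicit matrices of this size were known when $q$ is an even integer. Our main result is that for every $q>2$ and every $\epsilon>0$ a matrix with $N=O(n^{q/2})$ rows and distortion $1+\epsilon$ can be constructed deterministically in polynomial time. We work with blocks of coordinates, and construct $J=O(n^{q/2})$ matrices $T_i$ of size $d\times n$, with $d$ bounded in terms of $q$ and $\epsilon$, such that*

$$\frac1J\sum_i\|T_ix\|_2^2=\|x\|_2^2,\qquad \frac1J\sum_i\|T_ix\|_2^q\le(1+\epsilon)\|x\|_2^q. \tag{$\star$}$$

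*The blocks are built from tensor products of vectors of constant dimension, whose factors are selected by a tree code.*

## 1. Introduction

Let $A$ be an $N\times n$ matrix with $\|x\|_2\le\|Ax\|_q\le\Delta\|x\|_2$ for all $x\in\mathbb R^n$. Its range is called a *Euclidean section* of $\ell_q^N$ with distortion $\Delta$. Every row of $A$ has Euclidean norm at most $\Delta$. Hence, for $q>2$ and a standard Gaussian vector $g$,

$$n^{q/2}\le E\|g\|_2^q\le E\|Ag\|_q^q\le N\Delta^qE|g_1|^q .$$

Bounded distortion therefore requires $N=\Omega(n^{q/2})$. We ask whether this order can be reached *explicitly*, that is, by a deterministic algorithm running in time polynomial in $n$.

### 1.1. Prior work

Bennett, Dor, Goodman, Johnson and Newman [2] and Figiel, Lindenstrauss and Milman [3] showed that random subspaces reach the optimal order. Bourgain [4] obtained such subspaces spanned by characters, again by a random choice. The request for explicit Euclidean sections is an old one (see [5, Section 2.2] and [6, Section 4]). Most of the work has concerned $\ell_1$ [10, 11, 12], where the problem is still listed as open [14].

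When $q$ is even, $\|Ax\|_q^q$ is a polynomial in $x$ and algebraic methods apply. Rudin's construction [7] gives $N=O(n^{q/2})$ with bounded distortion. For isometric and almost isometric embeddings in this case see [8, 9].

For other $q$ one can pass to the next even integer. This gives $N=O(n^{\lceil q/2\rceil})$, for example $n^2$ in place of $n^{3/2}$ when $q=3$. One can also take tensor powers of a fixed section, as Indyk and Szarek [12] do for $\ell_1$. Each tensor factor then costs a constant, and the total loss is a small power of $n$. Łaba and Wang [13] combine a product estimate of this kind with random translations to prove restriction theorems for Cantor sets. To our knowledge, no explicit construction with $N=O(n^{q/2})$ and bounded distortion was known for any $q>2$ other than the even integers.

### 1.2. Our main result

**Theorem 1.** *Let $q>2$ and $0<\epsilon<1$. There are a constant $C=C(q,\epsilon)$ and a deterministic algorithm that, given $n$, outputs in time polynomial in $n$ a rational $N\times n$ matrix $A$ with $N\le Cn^{q/2}$ and*

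$$(1-\epsilon)\|x\|_2^q\le\frac1N\|Ax\|_q^q\le(1+\epsilon)\|x\|_2^q\qquad\text{for all }x\in\mathbb R^n. \tag{1}$$

If $q$ is irrational, the algorithm reads $O(\log\log n)$ of its digits.

Our starting point is the idea of Stojnic, Parvaresh and Hassibi [1] for block-sparse recovery. They measure a vector through the Euclidean norms of its blocks. These norms concentrate when the blocks are long, and a block length depending only on $\epsilon$ removes the loss of the coordinatewise method. We use this effect to remove the loss of the tensor product. We also use their method of proof, a covering of the sphere followed by a Chernoff bound, but only in constant dimension.

Forming blocks costs extra coordinates. To pay for them we use tensor frames that have too few vectors, so that some inputs produce very large coordinates. A tree code, in the sense of Schulman [15], makes these coordinates rare. The scheme of repeatedly embedding a block into shorter blocks is due to Indyk [10], and our blocks come from the small-bias sets of [16]. The analysis also uses two classical devices, the $TT^*$ argument and a stopping time of the rising-sun type.

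## 2. Block condition

From now on $|\cdot|$ is the Euclidean norm, $\#S$ is the size of a set, and $t_+=\max(t,0)$.

**Theorem 2.** *Suppose the rational $d\times n$ matrices $T_1,\dots,T_J$ satisfy $(\star)$ for all $x$, with $\epsilon/3$ in place of $\epsilon$. There is a rational $N_0\times d$ matrix $\Theta$, depending only on $d,q,\epsilon$, such that stacking $\Theta T_1,\dots,\Theta T_J$ gives a matrix satisfying (1).*

*Proof.* The average of $|\langle z,\xi\rangle|^q$ over $\xi$ in a sphere of suitable radius equals $|z|^q$. Approximating the uniform measure by a finite list of rational points gives $\Theta$ with $N_0^{-1}\|\Theta z\|_q^q\in[1-\epsilon/3,1+\epsilon/3]$ for all unit $z$. For unit $x$, the average of $|T_ix|^q$ is at most $1+\epsilon/3$ by assumption and at least $1$ by Jensen's inequality. Multiplying the bounds gives (1). ∎

We write $H$ for an arbitrary finite-dimensional Euclidean space. For $z\in\mathbb R^m$ and $y\in\mathbb R^m\otimes H$, the contraction of $y$ with $z$ is denoted by $z^Ty\in H$. Bounding a Gram matrix by its row sums gives

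$$\sum_i|z_i^Ty|^2\le\Big(\max_i\sum_j|\langle z_i,z_j\rangle|\Big)|y|^2. \tag{2}$$

We now fix the constants. Put $p=q/2$, $\alpha=p-1$ and $\kappa=\alpha/(1000p)$. Choose a rational $p_-$ with $0.94\alpha\le p_--1\le0.95\alpha$. For a rational $p_+>p$ put

$$\delta=\frac{p_+-p}{1000p},\quad\theta=\frac{p_+-p+\delta}{p_+-p_-},\quad\rho=\frac{\delta}{100p},\quad\chi=2\min\Big(\frac1{p_+},1-\frac1{p_+}\Big),\quad\eta=\frac{\rho\chi}{10}.$$

Choose $p_+$ so close to $p$ that $p_+-p\le0.04\alpha$ and $\theta(p_++1)\le\kappa/2$. Then

$$p_--1\ge0.9(p_+-1),\qquad\kappa<10^{-3},\qquad\delta\le\kappa/25,\qquad\eta\le\delta/50. \tag{3}$$

Let $w$ be a power of $4$ for which $w^{p_-}$ and $w^{p_+}$ are powers of $2$. Put

$$b=w^{p_+},\qquad Q=(8b^2)^{10},\qquad h=(\ln w)^2.$$

We identify the *symbols* $0,\dots,b-1$ with distinct elements of the field $\mathbb F_Q$. We take $w$ so large that Lemma 3 below holds and

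$$w^{0.6}\ge2h,\qquad\sum_{i\ge1}w^{-0.04i}\le\frac14,\qquad4(2h)^{p_++2}\le w^\eta. \tag{4}$$

All these constants depend only on $q$. The construction has three ingredients, whose proofs are in the appendices.

**Lemma 3.** *For large $w$ there are rational vectors $e(t,i)\in\mathbb R^w$ of norm $\sqrt w$, indexed by $t\in\mathbb F_Q$ and $0\le i<b$, with the following properties.*

1. *For each $t$ and $k$, the vectors $e(t,i)$ with $kw\le i<(k+1)w$ are orthogonal.*
2. *$|\langle e(t,i),e(t',i')\rangle|\le w^{0.51}$ whenever $(t,i)\ne(t',i')$.*
3. *For all $t$ and all $y\in\mathbb R^w\otimes H$,*
$$\sum_i\big(|e(t,i)^Ty|^2-h|y|^2\big)_+\le wh|y|^2.$$
4. *For all $t,c,g\in\mathbb F_Q$ with $g\neq0$ and all $y\in\mathbb R^w\otimes\mathbb R^w\otimes H$,*
$$\sum_{i,j}\big(|(e(t,i)\otimes e(c+gi,j))^Ty|^2-h|e(t,i)^Ty|^2\big)_+\le w^2h^3|y|^2.$$

**Lemma 4.** *In time $2^{O(K)}$ one can find $g_1,\dots,g_{3K}\in\mathbb F_Q$ with the following property. If $\ell\le3K$ and $\zeta_1,\dots,\zeta_\ell$ are differences of symbols with $\zeta_1\ne0$, then at most $\ell/10$ of the sums $\sum_{i\le k}g_{k+1-i}\zeta_i$, $1\le k\le\ell$, vanish. In particular $g_1\ne0$.*

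**Lemma 5.** *Let $4\le r\le2^\nu$ be a power of $4$. There is an explicit set $G\subset\mathbb F_2^\nu$ of size $r$ whose elements are distinguished by their first $\log_2r$ bits, and on which every nontrivial character has average at most $(\nu+1)/\sqrt r$ in absolute value.*

## 3. Probabilistic analysis of the block condition

The matrices in this section are deterministic, and expectations refer to a uniformly chosen index. Throughout, $K$ is assumed to exceed a constant depending on $q$.

### 3.1. A tensor frame with few vectors

Put $m=w^K$ and $\bar K=\lceil\theta K\rceil$. Consider the tree of depth $K$ whose $k$-th step has $b_k$ branches, where $b_k=w^{p_+}$ for $k\le K-\bar K$ and $b_k=w^{p_-}$ for the last $\bar K$ steps. A node of depth $k$ is a word $(u_1,\dots,u_k)$ with $0\le u_i<b_i$. By the choice of $\theta$, the number $M$ of leaves satisfies

$$m^{p-2\delta}\le M\le m^{p-\delta}. \tag{5}$$

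A *twist* is a word $\tau=(u_{1-2K},\dots,u_0)$ of $2K$ symbols. There are $m^{2p_+}$ twists. Given a twist and a node $v=(u_1,\dots,u_k)$, define

$$t_j=\sum_{1-2K\le i<j}g_{j-i}u_i,\qquad a_{\tau,v}=e(t_1,u_1)\otimes\cdots\otimes e(t_k,u_k).$$

Suppose two nodes of depth $k$ have their last common ancestor $\ell$ steps above them. Their factors have different indices at the first of these steps. By Lemma 4, their labels $t_j$ differ in at least $0.9(\ell-1)$ of the others. Lemma 3(2) gives

$$|\langle a_{\tau,v},a_{\tau,v'}\rangle|\le w^kw^{-0.44\ell}. \tag{6}$$

If the twists differ, Lemma 4 shows that at most $0.3K$ of the labels $t_1,\dots,t_K$ agree. Thus, for any leaves $u,u'$,

$$|\langle a_{\tau,u},a_{\tau',u'}\rangle|\le m\cdot m^{-1/3}\qquad(\tau\ne\tau'). \tag{7}$$

Fix $\tau$ and a unit vector $y\in\mathbb R^m\otimes H$, and put $F_v=|a_{\tau,v}^Ty|^2$. At depth $k$ we have $F_v\le w^k$. By Lemma 3(1), $F_v$ is the average of $F$ over the children of $v$.

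Let $v$ lie $\ell\geq1$ steps below a node $o$. We call $v$ *steep below $o$* if $F_v>w^{0.6i}F_{v^{(i)}}$ for all $1\le i\le\ell$, where $v^{(i)}$ is the ancestor $i$ steps above $v$.

**Lemma 6.** *Let $S$ be the set of nodes that lie $\ell$ steps below $o$ and are steep below $o$. Then $\sum_{v\in S}F_v\le2w^\ell F_o$ and $\#S\le2w^{0.4\ell}$.*

*Proof.* We use induction on $\ell$. We may assume $F_o>0$, since otherwise $S$ is empty. Write $\sum_SF_v=\sigma w^\ell F_o$. Steepness gives $\#S\le\sigma w^{0.4\ell}$.

Fix $v\in S$ and $i<\ell$. The members of $S$ below $v^{(i)}$ are steep below $v^{(i)}$, so there are at most $2w^{0.4i}$ of them. Apply (2) to $a_{\tau,o}^Ty$ and to the products of the last $\ell$ factors of the vectors $a_{\tau,v}$, $v\in S$. By (6) and (4),

$$\sigma\le1+\sum_{1\le i<\ell}2w^{0.4i}w^{-0.44i}+\sigma w^{0.4\ell}w^{-0.44\ell}\le\frac32+\frac\sigma4.$$

Hence $\sigma\le2$. ∎

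The next lemma shows that, after a few coordinates are deleted, the frame has a good moment of order $p_+$, although it has fewer than $m^p$ vectors.

**Lemma 7.** *For every $\tau$ and every unit $y$ there is a set $\mathcal E$ of at most $m^\kappa$ leaves such that, with sums taken over leaves,*

$$\sum_uF_u^p\le m^{p+\eta},\qquad\frac1M\sum_{u\notin\mathcal E}F_u^{p_+}\le m^\eta. \tag{8}$$

*Proof.* Choose a leaf uniformly, and let $F_0=1,F_1,\dots,F_K$ be the values along its path. Paths with $F_K=0$ can be ignored.

We cut the path into pieces, starting from $k=K$. Take the least $\ell\in\{1,\dots,k\}$ with $F_k\le w^{0.6\ell}F_{k-\ell}$. Call the steps $k-\ell+1,\dots,k$ a *segment*, and continue from $k-\ell$. When no such $\ell$ exists, call the remaining $k\ge0$ steps the *head*. A nonempty head ends at a node that is steep below the root. There are $2^K$ possible patterns of cuts.

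*Segments.* Let $s\in\{p,p_+\}$. Condition on the starting node $o$ of a prescribed segment of length $\ell$. Let $W$ be the value of $F$ at its end divided by $F_o$. Let $\mathcal S$ be the event that $\ell$ is the least admissible length at that end. This event depends only on $o$ and the next $\ell$ steps. We claim that

$$E[W^s;\mathcal S]\le(2h)^{p_++2}. \tag{9}$$

On $\mathcal S$ we have $W^s\le Ww^{0.6\ell(p_+-1)}$. There are three cases.

- Let $\ell=1$. Values $W\le2h$ contribute at most $(2h)^{p_+}$. For larger values $W\le2(W-h)_+$, so Lemma 3(3) gives $E[W;W>2h]\le2hw^{1-p_-}$. By (3), these values contribute at most $2h$.
- Let $\ell=2$, and let $W_1$ be the ratio in the first step. Minimality gives $W>w^{0.6}W_1\ge2hW_1$, so $W\le2(W-hW_1)_+$. The label following the child $i$ of $o$ has the form $c+g_1i$. Lemma 3(4) gives $E[W;\mathcal S]\le2h^3w^{2(1-p_-)}$, and by (3) the contribution is at most $2h^3$.
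- Let $\ell\ge3$. By minimality, the end of the segment is steep below the child of $o$ on the path. Lemma 6 gives $E[W;\mathcal S]\le2w^{(\ell-1)(1-p_-)}$. Since $0.6\ell\le0.9(\ell-1)$, the contribution is at most $2$ by (3).

This proves (9).

*Heads.* By Lemma 6, a head of length $k$ contributes at most $2w^{sk}/(b_1\cdots b_k)$ to $EF_k^s$. For $s=p$ this expression first decreases and then increases in $k$. It is therefore at most $2\max(1,m^p/M)=2m^p/M$. For $s=p_+$ and $k\le K-\bar K$ it equals $2$.

Put $\mu=w^{\bar K}$. Let $\mathcal E$ consist of the leaves descending from some node $v$, of depth $k>K-\bar K$, that is steep below the root and has $F_v>w^k/\mu$. By Lemma 6 there are at most $2\mu$ such nodes at each depth. Hence

$$\#\mathcal E\le2K\mu^{p_++1}\le2Kw^{p_++1}m^{\kappa/2}\le m^\kappa.$$

For leaves outside $\mathcal E$, a head of length $k>K-\bar K$ has $F_k\le w^k/\mu$. Such heads contribute to $EF_k^{p_+}$ at most

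$$\Big(\frac{w^k}{\mu}\Big)^{p_+-1}\frac{2w^k}{b_1\cdots b_k}\le2\mu^{1-p_+}\mu^{p_+-p_-}\le2.$$

For each pattern, apply (9) to the segments from the last to the first, and then apply the bound for the head. Sum over the patterns. Since $2\cdot2^K(2h)^{(p_++2)K}\le m^\eta$ by (4), we obtain (8). ∎

### 3.2. Grouping the coordinates into blocks

Write the symbols of a leaf in binary, starting with $u_1$. This identifies the leaves with $\mathbb F_2^\nu$, where $M=2^\nu$. Put $r=w^{\lceil\rho K\rceil}$, so that $m^\rho\le r\le m^{2\rho}$, and take $G$ from Lemma 5.

The *block* with index $B\in\mathbb F_2^\nu$ is the set $B+G$. Each leaf lies in $r$ of the $M$ blocks. Let $(f_z)_{z\in G}$ be the standard basis of $\mathbb R^r$, and define maps from $\mathbb R^m\otimes H$ to $H\otimes\mathbb R^r$ by

$$T_{\tau,B}\,y=\frac1{\sqrt r}\sum_{z\in G}(a_{\tau,B+z}^Ty)\otimes f_z,\qquad U_{\tau,B}=\sqrt{\frac rm}\;T_{\tau,B}.$$

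A direct calculation gives

$$U_{\tau,B}U_{\tau',B'}^T=I_H\otimes\Gamma,\qquad\Gamma_{zz'}=\frac1m\langle a_{\tau,B+z},a_{\tau',B'+z'}\rangle. \tag{10}$$

Two leaves of one block differ within their first $\lceil\rho K\rceil$ symbols. By (6), their vectors have inner product at most $m^{2/3}$ in absolute value. Together with (7) and $rm^{-1/3}\le m^{-1/4}$, this gives

$$\|U_{\tau,B}\|^2\le1+m^{-1/4},\qquad\|\Gamma\|\le m^{-1/4}\ \text{ if }\tau\ne\tau'. \tag{11}$$

Given $\tau$ and $y\neq0$, take the set $\mathcal E$ of Lemma 7 for $y/|y|$. Call a block *exceptional* if it meets $\mathcal E$, and *normal* otherwise. If $y=0$, all blocks are normal. Both the number of exceptional blocks and the size of their union are at most $r^2m^\kappa\le m^{2\kappa}$.

**Lemma 8.** *Let $y$ be a unit vector, let $B$ be uniform, and put $Z=|T_{\tau,B}y|^2$. Then*

$$EZ=1,\qquad EZ^p\le\frac{m^{p+\eta}}M\le m^{3\delta},\qquad E[Z^s;B\text{ normal}]\le1+m^{-\eta}\quad(s=p,p_+).$$

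*Proof.* We have $Z=(\mathcal AF)(B)$, where $\mathcal A$ averages over $B+G$. This gives $EZ=1$. The second claim follows from Jensen's inequality, (8) and (5).

On normal blocks $Z=\mathcal AF^\circ$, where $F^\circ$ agrees with $F$ off $\mathcal E$ and vanishes on $\mathcal E$. The operator $\mathcal A-E$ has norm at most $2$ on $L_1$ and $L_\infty$. By Lemma 5, it has norm at most $(\nu+1)m^{-\rho/2}$ on $L_2$. By the Riesz–Thorin theorem, its norm on $L_{p_+}$ is at most $2(\nu+1)m^{-\rho\chi/2}$. Since $\rho\chi/2=5\eta$, (8) gives

$$\|\mathcal AF^\circ\|_{L_{p_+}}\le1+2(\nu+1)m^{-4\eta}.$$

As $\nu=O(\log m)$, the last claim follows for both exponents. ∎

Thus passing to blocks replaces the factor $m^\eta$ in (8) by $1+m^{-\eta}$.

### 3.3. Composing the levels

Let $D^*$ be a large constant and let $n=w^{D_0}$ with $D_0\ge D^*$. As long as $D_{j-1}\ge D^*$, put

$$K_j=\lfloor D_{j-1}/3\rfloor,\qquad D_j=D_{j-1}-K_j+\lceil\rho K_j\rceil.$$

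Let $L$ be the first index with $D_L<D^*$, and put $d=w^{D_L}$.

*Level $j$* is the construction above with $K=K_j$. We denote its parameters by $m_j,M_j,r_j$. It maps $(\mathbb R^w)^{\otimes D_{j-1}}$ to $(\mathbb R^w)^{\otimes D_j}$ by contracting the first $K_j$ factors and appending $\mathbb R^{r_j}$ at the end. Since $K_j+K_{j+1}\le D_{j-1}$, level $j+1$ does not touch the factors appended by level $j$.

For large $D^*$ we have

$$m_j^{1/2}\le m_{j+1}\le m_j^{3/4},\qquad\prod_{i\ge j}m_i\le m_j^4,\qquad m_L\le w^{D^*}. \tag{12}$$

For each fixed $c>0$, the sum $\sum_jm_j^{-c}$ tends to zero as $D^*\to\infty$, uniformly in $n$. In particular we may assume that $\prod_j(1+m_j^{-1/4})\le2$ and $\sum_jm_j^{-1/10}\le1$.

Put $\sigma_j=(m_j/r_j)^p/M_j$. By (5) and $r_j^p\le m_j^{\delta/50}$, we have $m_j^{\delta/2}\le\sigma_j\le m_j^{2\delta}$. Let $C_0\ge1$ be a constant, to be chosen after $D^*$, and let $R$ be an integer with

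$$C_0\prod_j\sigma_j\le R\le2C_0\prod_j\sigma_j. \tag{13}$$

We take $n$ large enough that $R\le2C_0m_1^{8\delta}\le m_1^\kappa$.

A *path* is a sequence $\pi=(\tau,B_1,\dots,B_L)$. Here $\tau$ is one of $R$ fixed twists of level $1$, and $B_j$ is a block index of level $j$. Since $M_j\le m_{j+1}^{2p_+}$, we can regard the block indices of level $j$ as distinct twists of level $j+1$. Define

$$T_\pi=T^{(L)}_{B_{L-1},B_L}\cdots T^{(2)}_{B_1,B_2}T^{(1)}_{\tau,B_1}. \tag{14}$$

These are $d\times n$ matrices, and their number is

$$J=R\prod_jM_j\le2C_0\prod_j(m_j/r_j)^p=2C_0(n/d)^p. \tag{15}$$

Fix a unit vector $x$ and choose $\pi$ uniformly. Let $y_j$ be the image of $x$ after $j$ levels, and put $Z_j=|y_j|^2/|y_{j-1}|^2$, with $0/0=0$. Step $j$ is called normal or exceptional according to the status of $B_j$ for the input $y_{j-1}$. We first show that an exceptional step contributes little when it follows a normal one.

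**Lemma 9.** *For $j<L$, conditionally on the path before step $j$,*

$$E[(Z_jZ_{j+1})^p;\ j\text{ normal},\ j+1\text{ exceptional}]\le m_j^{-20\delta}.$$

*Proof.* Drop the index $j$, and mark the objects of level $j+1$ by primes. Assume that $y=y_{j-1}$ is a unit vector, and write $a_u$ for the vectors of the current twist. Put $k=\lceil K/(8p)\rceil$ and $s=w^k$. Then $s\ge m^{1/(8p)}$ and $s^{p_+}\le m^{1/6}\le m'^{1/3}$.

By Lemma 8, normal blocks with $Z_j>\sqrt s$ contribute at most

$$2s^{-(p_+-p)/2}m^{3\delta}\le2m^{-59\delta}. \tag{16}$$

For each $B$, let $V_B$ be the union of the exceptional blocks of the next level. Then $\#V_B\le m^{2\kappa}$. For a leaf $v$ of that level put

$$F(B,v)=|a_{B,v}'^{\,T}\,T_By|^2=\frac1r\sum_{u\in B+G}|(a_u\otimes a'_{B,v})^Ty|^2.$$

If $Z_j\le\sqrt s$, then $F(B,v)\le m'\sqrt s$. Apply Jensen's inequality inside each block of the next level, and recall that each $v$ lies in $r'$ blocks. The contribution of the indices $B$ with $Z_j\le\sqrt s$ is then at most

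$$\frac{(m'\sqrt s)^{\alpha}}{MM'}\sum_B\sum_{v\in V_B}F(B,v). \tag{17}$$

Fix a node $o$ of depth $K-k$. For a leaf $u$ below $o$, write $a_u=a_o\otimes z_u$, where $|z_u|^2=s$. Consider the vectors $z_u\otimes a'_{B,v}$, indexed by the triples with $u$ below $o$, $u\in B+G$ and $v\in V_B$.

There are at most $s^{p_+}rm^{2\kappa}$ triples, and at most $rm^{2\kappa}$ of them have a given $B$. Different $B$ are different twists of the next level. By (7), the absolute row sums of the Gram matrix are at most

$$sm'\,rm^{2\kappa}(1+s^{p_+}m'^{-1/3})\le2sm'rm^{2\kappa}.$$

Apply (2) to $a_o^Ty$ and sum over $o$. The sum of the values $|a_o^Ty|^2$ equals the number of nodes $o$, which is at most $Ms^{-p_-}$. Hence the double sum in (17) is at most $2Mm'm^{2\kappa}s^{1-p_-}$. Therefore (17) is at most

$$2\,\frac{m'^p}{M'}\,m^{2\kappa}s^{-0.44\alpha}\le2m^{2\delta-53\kappa}.$$

Adding (16) proves the lemma. ∎

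It remains to treat a run of exceptional steps that starts at the first level. Here we must prevent the factors $m_i^\eta$ from accumulating.

**Lemma 10.** *For $1\le j\le L$,*

$$X_j:=E[\,|y_j|^q;\ \text{steps }1,\dots,j\text{ exceptional}]\le\frac{5^pm_j^{\delta/25}}{C_0\prod_{i>j}\sigma_i}.$$

*Proof.* Let $q^*=q/(q-1)<2$. Call a family of partial paths $(B_i,\dots,B_j)$ with a fixed initial twist *thin* if, at each level $k$, every prefix has at most $m_k^{2\kappa}$ continuations. By (12), a thin family has at most $m_i^{8\kappa}$ members. Let $U_\pi$ be the product of the maps $U$ along a partial path. Let $\Lambda_i$ be the least constant such that

$$\Big|\sum_\pi U_\pi^Tc_\pi\Big|^2\le\Lambda_i\Big(\sum_\pi|c_\pi|^{q^*}\Big)^{2/q^*} \tag{18}$$

for all thin families and all vectors $c_\pi$. By duality, (18) is equivalent to $\sum_\pi|U_\pi y|^q\le\Lambda_i^p|y|^q$ for all $y$. Lemma 8 gives $\Lambda_j^p\le r_j^pm_j^\eta\le m_j^{\delta/25}$.

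Let $i<j$, and expand the square in (18). By (11), and because $2/q^*\ge1$, the pairs of paths with the same first block contribute at most

$$(1+m_i^{-1/4})\Lambda_{i+1}\Big(\sum_\pi|c_\pi|^{q^*}\Big)^{2/q^*}.$$

Now let $\pi,\pi'$ begin with $(B,C)$ and $(B',C')$, where $B\ne B'$. Level $i+1$ does not touch the factors appended by level $i$, so (10) gives

$$U^{(i+1)}_{B,C}\,U^{(i)}_{\tau,B}\,\big(U^{(i)}_{\tau,B'}\big)^T\big(U^{(i+1)}_{B',C'}\big)^T=I\otimes\Gamma\otimes\Gamma'.$$

By (11), $\|\Gamma\|\le2$ and $\|\Gamma'\|\le m_{i+1}^{-1/4}\le m_i^{-1/8}$. The later levels cost a factor of at most $2$, so $\|U_\pi U_{\pi'}^T\|\le4m_i^{-1/8}$. By the Cauchy–Schwarz inequality, all such pairs contribute at most

$$4m_i^{-1/8}m_i^{8\kappa}\sum_\pi|c_\pi|^2\le m_i^{-1/10}\Big(\sum_\pi|c_\pi|^{q^*}\Big)^{2/q^*}.$$

Thus $\Lambda_i\le(1+m_i^{-1/4})\Lambda_{i+1}+m_i^{-1/10}$, and so $\Lambda_1\le2\Lambda_j+2$.

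Finally, take one thin family starting at level $1$ for each of the $R$ initial twists. Paths with different initial twists satisfy $\|U_\pi U_{\pi'}^T\|\le2m_1^{-1/4}$, and there are at most $m_1^{9\kappa}$ paths in all. The same expansion proves (18) for the union, with constant $\Lambda_1+1\le5m_j^{\delta/(25p)}$.

The paths whose first $j$ steps are exceptional form such a union. For them $\sum_\pi|U_\pi x|^q\le5^pm_j^{\delta/25}$. To obtain $X_j$ we multiply this sum by $\prod_{i\le j}(m_i/r_i)^p$ and divide by $RM_1\cdots M_j$. The lemma follows from (13). ∎

We can now combine the estimates.

**Theorem 11.** *For every $\epsilon>0$ one can choose $D^*$ and $C_0$ so that, for all sufficiently large powers $n$ of $w$, the matrices (14) satisfy $(\star)$.*

*Proof.* The identity in $(\star)$ follows from $EZ=1$ in Lemma 8.

Condition on the first $j<L$ steps, and consider the paths for which step $j+1$ is normal. Either all the remaining steps are normal, or there is a first exceptional step $k+1>j+1$. In the second case we apply Lemma 9 to the steps $k,k+1$ and Lemma 8 to the other steps. By (12), the steps after $k+1$ cost at most $m_k^{12\delta}$. Hence

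$$E[(Z_{j+1}\cdots Z_L)^p;\ j+1\text{ normal}]\le Y:=\prod_i(1+m_i^{-\eta})\Big(1+\sum_km_k^{-8\delta}\Big).$$

Splitting the paths according to the length of their initial exceptional run gives

$$E|T_\pi x|^q\le Y\Big(1+\sum_{j=1}^LX_j\Big).$$

For $j<L$ we have $\sigma_{j+1}\ge m_j^{\delta/4}$. Lemma 10 and (12) therefore give

$$\sum_{j=1}^LX_j\le\frac{5^p}{C_0}\Big(w^{\delta D^*}+\sum_{j<L}m_j^{-\delta/5}\Big).$$

First choose $D^*$ so that $Y\le\sqrt{1+\epsilon}$. Then choose $C_0$ so that $1+\sum_jX_j\le\sqrt{1+\epsilon}$. Neither choice depends on $n$ or $x$. ∎

## 4. Computing the matrix

The vectors of Lemma 3 and the matrices $\Theta$ for $d<w^{D^*}$ form a finite table that does not depend on $n$. The algorithm stores this table.

**Algorithm 1** Construction of a Euclidean section of $\ell_q^N$

**Input:** the dimension $n$. **Output:** a matrix $A$ satisfying (1).

1. Take the constants of Theorem 11 for $\epsilon/3$. Let $\tilde n\geq n$ be the least power of $w$ to which that theorem applies.
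2. Compute $K_1,\dots,K_L$ and $R$ for $\tilde n$.
3. For each level, find the sequence of Lemma 4 and the set of Lemma 5.
4. For each path $\pi$, compute $\Theta T_\pi$.
5. Stack these matrices and return the first $n$ columns.

*Proof of Theorem 1.* Theorems 2 and 11 give (1). Since $\tilde n=O(n)$, (15) gives $N=O(n^{q/2})$. There are $O(\log\log n)$ levels, and each has $K_j=O(\log n)$, so step 3 takes polynomial time. Step 4 forms polynomially many products of $L+1$ rational matrices of polynomial size, whose entries have $O(\log n)$ bits. Apart from the stored constants, $q$ enters only in (13), where $O(\log\log n)$ digits suffice. ∎

The constants are very large, so the algorithm is not intended for numerical use.

## 5. Conclusion

For every $q>2$ we have constructed, in deterministic polynomial time, almost Euclidean subspaces of $\ell_q^N$ of dimension $\Omega(N^{2/q})$. This order is the largest possible. The gain in Lemma 9 comes from the polynomial redundancy available when $q>2$, so the argument does not settle the case of $\ell_1$. Our subspaces are not spanned by characters, and it would be interesting to know whether the method can produce explicit versions of Bourgain's sets [4].

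## A. Proof of Lemma 3

For each $t$, let the vectors $e(t,i)$ be $\sqrt w$ times the rows of $b/w$ Haar orthogonal matrices, all independent. Property 1 is immediate. For rows of different matrices, property 2 fails with probability at most $2\exp(-w^{0.02}/2)$, and the number of pairs is polynomial in $w$.

It suffices to prove properties 3 and 4 for $H=\mathbb R$. Indeed, all the squared norms are sums over an orthonormal basis of $H$, and $t\mapsto t_+$ is subadditive.

The inner products of a fixed unit vector with the scaled rows of one matrix form a vector $\sqrt w\,\xi$, with $\xi$ uniform on the sphere. Write a standard Gaussian vector as $\gamma=|\gamma|\xi$. Then $E|\gamma|\ge\sqrt{w/2}$. The function $\Phi(z)=\exp(\frac18\sum_i(z_i^2-h)_+)$ is convex and nondecreasing in each $|z_i|$. Jensen's inequality in the variable $|\gamma|$ gives

$$E\Phi(\sqrt w\,\xi)\le E\Phi(\sqrt2\,\gamma)\le(1+\sqrt2e^{-h/8})^w.$$

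Now let $S$ be the sum of $(\langle e,y\rangle^2-h)_+$ over the scaled rows $e$ of at most $b^2/w$ independent matrices, each matrix having its own fixed unit vector $y$. For large $w$ we get $Ee^{S/8}\le2$, and so

$$P(S>\lambda)\le2e^{-\lambda/8}. \tag{19}$$

On the unit sphere, the left sides of properties 3 and 4 are Lipschitz with constants polynomial in $w$. They are therefore determined to within $1$ by nets of sizes $e^{O(w\ln w)}$ and $e^{O(w^2\ln w)}$, respectively. Taking $\lambda=wh/2$ in (19), with a union bound over the first net and over $t$, proves property 3 with probability tending to one.

For property 4, fix $t,c,g$ and a point $y$ of the second net. Condition on the matrices with label $t$, and put $F_i=|e(t,i)^Ty|^2$. The labels $c+gi$ are distinct. We split the indices $i$ into three groups.

- The indices with $0<F_i\le2h$ and $c+gi\ne t$ contribute at most $2hS$, with $S$ as in (19). This exceeds $w^2h^3/2$ with probability at most $2e^{-w^2h^2/32}$.
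- When property 3 holds, the indices with $F_i>2h$ have $\sum F_i\le2wh$, and each contributes at most $whF_i$. Their total is at most $2w^2h^2$.
- At most one index has $c+gi=t$. When property 3 holds, it contributes at most $w^2h$.

A union bound over the net and the at most $Q^3$ triples $(t,c,g)$ proves property 4 with probability tending to one.

For large $w$, properties 2–4 thus hold with strict inequalities on the unit sphere. They persist under small perturbations of the matrices. Rational orthogonal matrices are dense in the orthogonal group and $\sqrt w$ is an integer, so the vectors can be taken rational. ∎

## B. Proofs of Lemmas 4 and 5

Lemma 4 is the usual random convolutional construction of a tree code (cf. [15]). Choose the $g_k$ uniformly and independently. The $k$-th sum is $g_k\zeta_1$ plus a function of $g_1,\dots,g_{k-1}$, so the sums are independent and uniform. More than $\ell/10$ of them vanish with probability at most $2^\ell Q^{-\ell/10}$. There are at most $b^{2\ell}$ sequences $\zeta$ of length $\ell$. The total failure probability is thus at most $\sum_{\ell\ge1}4^{-\ell}<1$. Trying all $Q^{3K}$ choices against all sequences takes time $2^{O(K)}$. ∎

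Lemma 5 is a small modification of the powering construction of [16]. Write $r=2^{2k}$ and put $D=\lceil\nu/k\rceil\ge2$. For $y,z\in\mathbb F_{2^k}$, take the first $\nu$ bits of $(y,yz,\dots,yz^{D-1})$. On this list, a nontrivial character equals $(-1)^{\mathrm{Tr}(yf(z))}$ for a nonzero polynomial $f$ of degree less than $D$. Its average is the fraction of $z$ with $f(z)=0$, which is at most $(D-1)2^{-k}$.

Replace the entries with $y=0$ by $(0,z,0,\dots,0)$. This changes each average by at most $2\cdot2^{-k}$. The first $2k$ bits now distinguish all $r$ entries. ∎
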